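\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\im}{\operatorname{im}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{\textbf{Manifold calculus and embeddings of polyhedra in codimension at least three}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a compact polyhedron of dimension $m$, and let $n\ge m+3$. We show that there is a number $k$, depending only on $m$, such that $K$ embeds in $\R^n$ if and only if there is a continuous map $K^k\to(\R^n)^k$ which preserves and reflects equalities between coordinates. We also show that two piecewise linear embeddings of a connected $K$ are isotopic as soon as their $k$th powers are homotopic through such maps. This extends the Haefliger--Weber criteria from the metastable range to all codimensions at least three. It implies that one finite stage of the Taylor tower of manifold calculus decides both existence and isotopy of embeddings of polyhedra. The proof reduces the embedding problem to the realization of an explicit diagram of chain complexes by simply connected spaces.
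\end{abstract}

\tableofcontents

\section{Introduction}

Manifold calculus studies a contravariant functor on open sets through its values on disjoint unions of at most $k$ balls. Weiss \cite{We99} proved that these values determine the polynomial functors of degree $\le k$, and Pryor \cite{Pr} showed that the balls may be taken from any good basis. Songhafouo Tsopm\'en\'e and Stanley \cite{ST} extended both results to functors with values in a simplicial model category, and Arakawa \cite{Ar} treated $\infty$-categories. The motivation for this theory is geometric. One wants to decide, by looking at $k$ points at a time, whether an object embeds in Euclidean space and whether two embeddings are isotopic.

For smooth manifolds in codimension at least three this was achieved by Goodwillie, Klein and Weiss \cite{GW,GK}. Versions in terms of configuration spaces, and for topological embeddings of manifolds, are due to Boavida de Brito and Weiss \cite{BW18,BW24} and to Krannich and Kupers \cite{KK}.

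For polyhedra the known answer is more restricted. By the theorem of Weber \cite{Web}, which parallels that of Haefliger \cite{Ha}, an $m$-dimensional polyhedron $K$ embeds in $\R^n$ if and only if there is an equivariant map from $K\times K$ minus the diagonal to $S^{n-1}$, \emph{provided that $2n\ge 3m+3$}. For $2n\ge 3m+4$ such maps also classify embeddings up to isotopy. Outside this \emph{metastable range} the criterion fails \cite{SS,SSS}. It is an old idea to repair it with higher Cartesian powers (see \cite{Gr,Sk}). Tillmann \cite{Ti1} adapted manifold calculus to simplicial complexes, and Arone and Krushkal \cite{AK} derived higher embedding obstructions from it. To our knowledge, no criterion of this kind was known to be complete for polyhedra beyond the metastable range. We give one in every codimension at least three.

\begin{defn}\label{formal}
A \emph{formal embedding of order $k$} of $K$ in $\R^n$ is a continuous map $F=(F_1,\dots,F_k)\colon K^k\to(\R^n)^k$ such that, for all $x\in K^k$ and all $a,b$,
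\[
F_a(x)=F_b(x)\iff x_a=x_b .
\]
\end{defn}

We do not require equivariance, nor any compatibility with forgetting points. The $k$th power $f^k$ of an embedding $f$ is a formal embedding. By repeating a coordinate, a formal embedding of order $k$ gives one of every smaller order.

\begin{thm}\label{main}
For every $m$ there is an integer $k(m)$ with the following property. Let $K$ be a compact polyhedron of dimension $\le m$, and let $n\ge m+3$. Then $K$ has a PL embedding in $\R^n$ if and only if it has a formal embedding of order $k(m)$ in $\R^n$.
\end{thm}

Our second result is the corresponding statement for isotopy.

\begin{thm}\label{isotopy}
Let $K$ and $n$ be as in Theorem~\ref{main}, let $e$ be the number of components of $K$, and put $k=e\cdot k(m)$. Let $f_0,f_1\colon K\to\R^n$ be PL embeddings. If $f_0^k$ and $f_1^k$ are homotopic through formal embeddings, then $f_0$ and $f_1$ are PL ambient isotopic in $S^n=\R^n\cup\{\infty\}$.
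\end{thm}

It matters that $F$ is defined along the diagonals. The examples of \cite{SS,SSS} do not embed, but they have maps to $\R^n$ with arbitrarily small point inverses. Hence each of their configuration spaces maps equivariantly to that of $\R^n$.

In the language of manifold calculus the two theorems read as follows. Let $\cB$ be any basis for the topology of $K$, and let $\cB_k(K)$ be the poset of disjoint unions of at most $k$ elements of $\cB$. As in \cite{ST}, put
\[
T_k\Emb(K,\R^n):=\holim_{V\in\cB_k(K)}\Emb(V,\R^n),
\]
where $\Emb$ denotes the space of topological embeddings.

\begin{coro}\label{tower}
Let $\dim K\le m\le n-3$. Then $K$ has a PL embedding in $\R^n$ if and only if $T_{k(m)}\Emb(K,\R^n)$ is nonempty. For $k=e\cdot k(m)$, two PL embeddings which lie in the same path component of $T_k\Emb(K,\R^n)$ are ambient isotopic in $S^n$.
\end{coro}

The proofs pass through a second criterion. Triangulate $K$, and let $K_+$ be the poset of its simplices, including the empty one. Write $|\sigma|$ for the number of vertices of $\sigma$. For $\sigma\in K_+$, let $D(\sigma)$ be the chain complex with one generator in degree $n-|\tau|$ for each simplex $\tau\supseteq\sigma$ of $K_+$, and with the simplicial coboundary as differential. The inclusions $D(\tau)\subseteq D(\sigma)$ make $D$ a diagram on $K_+^{\rm op}$.

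\begin{defn}\label{realization}
A \emph{realization} of $D$ is a diagram $C$ of simply connected spaces on $K_+^{\rm op}$, together with an equivalence of diagrams of chain complexes $\widetilde C_*(C)\simeq D$.
\end{defn}

\begin{thm}\label{moore}
If $\dim K\le n-3$, then $K$ has a PL embedding in $\R^n$ if and only if $D$ has a realization.
\end{thm}

For an actual embedding, $C(\emptyset)$ is the complement of $K$ in $S^n$, and $C(\sigma)$ is its complement near $\sigma$. The ``if'' part is a polyhedral form of the Browder--Casson--Haefliger--Sullivan--Wall theorem \cite[Chapter 11]{Wa}. Its proof is in the spirit of stratified surgery \cite{BQ}.

The main work is to build $C$ from a formal embedding. Tillmann and Weiss \cite{TW} and Tillmann \cite{Ti2} recover the complement of an \emph{actual} embedding from the complements of finite subsets. We turn this idea into a construction, which needs no embedding and also produces all the local complements.

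Our $k(m)$ is explicit, but grows like $m^{O(m)}$. The estimates of \cite{GK} suggest the following sharp bound, which we do not prove.

\begin{conj}
If $n\ge m+3$, $j(n-m-2)\ge m-1$, $j\geq 2$, and $T_j\Emb(K,\R^n)\neq\emptyset$, then $K$ embeds in $\R^n$.
\end{conj}

\textbf{Outline of the paper}
\begin{itemize}
\item Section~\ref{s:notation} fixes notation and constants.
\item Section~\ref{s:holim} proves two lemmas on homotopy limits. One removes unwanted homology in high degrees, and the other computes the homology of the limit of a punctured cube.
\item Section~\ref{s:samples} replaces $K$ by finite samples depending on a parameter in a simplex. We show that complements of samples yield a realization of $D$, and that samples of subcomplexes of bounded size are enough.
\item Section~\ref{s:formal} constructs these complements from a formal embedding.
\item Section~\ref{s:surgery} turns a realization into an embedding by surgery.
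\item Section~\ref{s:proofs} assembles the proofs of the main results.
\end{itemize}

\section{Notation}\label{s:notation}

\begin{itemize}
\item $K$ is a nonempty finite simplicial complex of dimension $\le m$, with totally ordered vertices. We assume $m\ge1$ and $n\ge m+3$. We let $U_\sigma$ be the open star of $\sigma\in K$, and put $U_\emptyset:=K$.
\item Diagrams are homotopy coherent. The \emph{dimension} of a poset is that of its nerve. For an abelian group $G$, we write $G[j]$ for $G$ placed in degree $j$.
\item A cube is \emph{$\kappa$-cartesian} if the map from its initial vertex to the homotopy limit of the rest is $\kappa$-connected. The term \emph{$\kappa$-cocartesian} is dual. A \emph{punctured cube} is a cube without its initial vertex.
\item We use the constants
\[
p:=m(n+m),\qquad \ell:=p+m+1,\qquad \nu:=2^{m+1}(\ell+2),
\]
\[
k(m,n):=\nu p^m+\nu+\ell+n+5,\qquad k(m):=k(m,2m+1).
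\]
\item $\cP$ is the poset of nonempty subsets of $[p]=\{0,\dots,p\}$, and $\Delta^S\subseteq\Delta^p$ is the closed face spanned by $S\in\cP$. The poset $K_+^{\rm op}\times\cP$ has dimension $\le\ell$.
\item We fix a vertex $v_0$ of $K$. We let $\cA$ be the poset of subcomplexes containing $v_0$, and $\cF\subseteq\cA$ the subposet of those with at most $\nu$ simplices.
\end{itemize}

\section{Homotopy limits}\label{s:holim}

This section supplies the two tools with which we build diagrams of spaces.

\begin{defn}
Fix $h\ge2$, and let $Y$ be a diagram of simply connected spaces. A \emph{truncation} of $Y$ is a map $X\to Y$ from a diagram of simply connected spaces such that, objectwise, $H_jX\cong H_jY$ for $j\le h$ and $H_jX=0$ for $j>h$.
\end{defn}

In all applications $h=n-1$.

\begin{lem}\label{trunc}
Let $Y$ be a diagram of simply connected spaces on a finite poset of dimension $\le d$. Assume that $H_jY(i)=0$ for all $i$ and $h<j\le h+d+1$. Then $Y$ has a truncation, and any two truncations are equivalent over $Y$.
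\end{lem}

\begin{proof}
We argue by induction over the poset. Suppose $X$ is defined below $i$, and put $L:=\hocolim_{i'<i}X(i')$. The homology of $L$ vanishes in degrees $\ge h+d$. Put $s:=h+d+1$. Attach cells of dimension $\le s$ to $L$ to obtain an $s$-connected map $X_1\to Y(i)$.

The space $X_1$ is simply connected and has no homology above degree $s$. The group $H_sX_1$ is free, since it injects into $H_s(X_1,L)$. Since $H_sY(i)=0$, the map
\[
\pi_{s+1}(Y(i),X_1)\cong H_{s+1}(Y(i),X_1)\longrightarrow H_sX_1
\]
is onto. Attaching $(s+1)$-cells along lifts of a basis of $H_sX_1$ gives the required $X(i)$.

Let $X\to Y$ and $X'\to Y$ be two truncations. The second map is objectwise $s$-connected. The pair $(X(i),L)$ has no homology above degree $h+d$, hence no cohomology above degree $s$. So all obstructions to lifting $X\to Y$ to $X'$, one object at a time, vanish. A lift is a homology isomorphism, hence an equivalence.
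\end{proof}

We recall two theorems of Goodwillie \cite[Theorems 2.5 and 2.6]{Go92} about a cube of spaces of dimension $q$. Let $\kappa$ be a nondecreasing function, and let $\mu$ be the minimum of $\sum\kappa(r_\alpha)$ over all partitions $q=\sum r_\alpha$ into positive integers.
\begin{enumerate}
\item[(G1)] If every $r$-face containing the initial vertex is $\kappa(r)$-cocartesian, then the cube is $(1-q+\mu)$-cartesian.
\item[(G2)] If every $r$-face containing the terminal vertex is $\kappa(r)$-cartesian, then the cube is $(q-1+\mu)$-cocartesian.
\end{enumerate}
The next lemma combines them. For similar arguments see \cite{Go98}.

\begin{lem}\label{cube}
Let $Y$ be a punctured $q$-cube of simply connected spaces, $q\ge2$, and let $\gamma>0$. Assume that, for each face of $Y$ of dimension $r\ge1$, the total cofibre of the chain complexes has no homology in degrees $\le\lceil r(1+\gamma)\rceil$. Then $\holim Y$ is simply connected, and
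\[
\widetilde C_*(\holim Y)\longrightarrow\holim\widetilde C_*(Y)
\]
is an isomorphism on homology in degrees $\le q\gamma+1$.
\end{lem}

\begin{proof}
A homotopy colimit of simply connected spaces over a contractible poset is simply connected. So each $r$-face is $\lceil r(1+\gamma)\rceil$-cocartesian by the Hurewicz theorem. By (G1) it is $\lceil1+r\gamma\rceil$-cartesian, and in particular $2$-cartesian.

Index $Y$ by the nonempty subsets of $\{0,\dots,q-1\}$, and let $X_j$ be the homotopy limit over the nonempty subsets of $\{0,\dots,j\}$. The map $X_j\to X_{j-1}$ is a homotopy pullback of
\[
Y(\{j\})\longrightarrow\holim_{\emptyset\ne S\subseteq[j-1]}Y(S\cup\{j\}),
\]
so it is $2$-connected. Thus every $X_j$ is simply connected.

Complete $Y$ to a cartesian cube. In (G2) only partitions with at least two parts contribute, so this cube is $\lceil q+1+q\gamma\rceil$-cocartesian. The total fibre of a $q$-cube of chain complexes is the $q$-fold desuspension of its total cofibre. Hence the fibre of the map in the statement has no homology in degrees $\le q\gamma+1$.
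\end{proof}

\section{Samples}\label{s:samples}

We reduce the realization of $D$ to the realization of a diagram of free abelian groups by wedges of $(n-1)$-spheres. The results to be used later are Propositions~\ref{tot} and~\ref{helly} and Lemma~\ref{actual}.

\subsection{The groups $H(\sigma,S,A)$}

Let $A\subseteq K$ be a subcomplex and $S\in\cP$. Let $A_S$ be the set of order-preserving maps $x$ from $S$ to the vertices of $A$ whose image is a simplex of $A$. For $t\in\Delta^S$ put
\[
x(t):=\sum_{i\in S}t_i\,x(i)\in A .
\]
We think of $\{x(t):x\in A_S\}$ as a finite sample of $A$. The following facts are immediate.
\begin{itemize}
\item For $S\subseteq S'$, restriction $A_{S'}\to A_S$ is onto, and $x(t)=(x|_S)(t)$ for $t\in\Delta^S$.
\item For $t$ in the interior of $\Delta^S$, the points $x(t)$, $x\in A_S$, are distinct. Indeed, $x(t)$ determines $\im x$ and the partial sums of $t$ at the places where $x$ jumps.
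\item The set $\{t\in\Delta^S:x(t)\in U_\sigma\}$ is convex and open in $\Delta^S$. It is nonempty exactly when $\sigma\subseteq\im x$.
\end{itemize}

For $A\in\cA$ define
\[
H(\sigma,S,A):=\begin{cases}
\{\text{functions }A_S\to\Z\text{ supported on }\{x:\sigma\subseteq\im x\}\}&\text{if }\sigma\ne\emptyset,\\
\{\text{functions }A_S\to\Z\}/\text{constants}&\text{if }\sigma=\emptyset.
\end{cases}
\]
This is a diagram of free abelian groups on $K_+^{\rm op}\times\cP\times\cA^{\rm op}$.

\begin{lem}\label{algebra}
\begin{enumerate}
\item[(i)] There are natural equivalences
\[
\holim_{\cP}\Z^{A_S}\simeq C^{-*}(A)\quad\text{and}\quad \holim_{\cP}H(\sigma,S,K)[n-1]\simeq D(\sigma).
\]
\item[(ii)] The total cofibre of an $r$-face of the punctured cube $S\mapsto H(\sigma,S,K)$ has homology only in degree $0$. It is acyclic if $r>m$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The sets $A_S$ come from the simplicial set associated with $A$. The functor $\cP\to\Delta_{\le p}$ is homotopy left cofinal \cite[Theorem 6.7]{Si}. So the homotopy limit of a cosimplicial abelian group over $\cP$ is its normalized complex in degrees $\le p$. As $p\ge m$, we obtain simplicial cochains. These are taken relative to $K\setminus U_\sigma$ if $\sigma\ne\emptyset$, and modulo constants if $\sigma=\emptyset$. The quotient map from $D(\emptyset)$ to the latter complex is a quasi-isomorphism.

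(ii) Constant functors have acyclic faces, so we may ignore the constants. Filter by the simplex $\tau=\im x$. The graded piece for $\tau$, with $j=\dim\tau$, is the group of functions on the order-preserving surjections $S\to[j]$. Such a surjection is a choice of $j$ gaps between consecutive elements of $S$.

Send the gap between $a<b$ to $b-a$ in the augmentation kernel $\widetilde\Z[S]$. When $S$ is enlarged, a gap goes to the sum of the gaps that it contains. So the graded piece is naturally $\bigwedge^j\widetilde\Z[S]$.

Consider a face $V\mapsto S_0\cup V$, $V\subseteq T$, and choose $s_0\in S_0$. On this face $\bigwedge^j\widetilde\Z[S]$ has a basis, natural for inclusions, indexed by the $j$-element subsets of $S\setminus\{s_0\}$. The total cofibre is therefore concentrated in degree $0$, with basis those subsets which contain $T$. There are none if $|T|>j$.
\end{proof}

\subsection{Sampled realizations}

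\begin{defn}
Let $\mathcal G\subseteq\cA$. A \emph{sampled realization over $\mathcal G$} is a diagram $Y$ of simply connected spaces on $K_+^{\rm op}\times\cP\times\mathcal G^{\rm op}$, with reduced homology concentrated in degree $n-1$, together with a natural isomorphism $H_{n-1}Y\cong H$. Equivalences are required to respect this isomorphism.
\end{defn}

Since the homology lies in a single degree, $\widetilde C_*(Y)\simeq H[n-1]$ canonically.

\begin{prop}\label{tot}
Let $Y$ be a sampled realization over $\cA$. Then the diagram $\sigma\mapsto\holim_{S\in\cP}Y(\sigma,S,K)$ has a truncation, unique up to equivalence. This truncation is a realization of $D$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{cube} with $q=p+1$ and $\gamma=1/m$. Its hypothesis holds by Lemma~\ref{algebra}(ii), because
\[
\lceil r(1+\gamma)\rceil=r+1\le n-2\qquad\text{for }1\le r\le m .
\]
So the homotopy limit is simply connected. By Lemma~\ref{algebra}(i), its reduced chains map naturally to $D(\sigma)$, by a homology isomorphism in degrees $\le n+m+1$. The complex $D(\sigma)$ has no homology above degree $n-1$, and $K_+$ has dimension $\le m+1$. Now use Lemma~\ref{trunc}.
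\end{proof}

The next result is the reason why $k(m)$ does not depend on the size of $K$.

\begin{prop}\label{helly}
Every sampled realization over $\cF$ extends to one over $\cA$. Two sampled realizations over $\cA$ which are equivalent over $\cF$ are equivalent.
\end{prop}

\begin{proof}
Suppose $Y$ is defined over a downward closed family containing $\cF$, and let $A$ be minimal outside this family. Let $\tau_1,\dots,\tau_q$ be the maximal simplices of $A$ other than $\{v_0\}$. Since $A$ has more than $\nu$ simplices, $q\ge\ell+2$. For $V\subseteq\{1,\dots,q\}$, let $A^V$ be obtained from $A$ by deleting the open simplices $\tau_i$, $i\in V$.

Let $Y'(\sigma,S)$ be the homotopy limit of $Y(\sigma,S,A')$ over all proper subcomplexes $A'\in\cA$ of $A$. Each such $A'$ lies in a smallest $A^V$, and this $V$ is nonempty. So $Y'$ is also the homotopy limit of the punctured cube $V\mapsto Y(\sigma,S,A^V)$.

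The sets $(A^V)_S$ arise from $A_S$ by deleting pairwise disjoint subsets. Therefore the edges of the cube $V\mapsto H(\sigma,S,A^V)$ are surjective, and its faces of dimension $\ge2$ have acyclic total cofibre. Lemma~\ref{cube} applies with $\gamma=n-2$. It shows that $Y'$ is simply connected, with the reduced homology of $H(\sigma,S,A)[n-1]$ in degrees $\le q(n-2)+1$. This bound is at least $n+\ell$.

By Lemma~\ref{trunc}, the diagram $Y'$ on $K_+^{\rm op}\times\cP$ has a truncation, unique up to equivalence over $Y'$. Such a truncation is exactly what is needed to extend $Y$ to $A$. Both assertions follow by induction.
\end{proof}

\subsection{Complements of moving points}

\begin{lem}\label{thom}
Let $B$ be a polyhedron and $O\subseteq B\times\Delta^S\times S^n$ an open set. Let $g_x\colon B\times\Delta^S\to\R^n$, $x\in A_S$, be continuous maps whose values are pairwise distinct over the interior of $\Delta^S$. Let $Y\subseteq O$ be the complement of their graphs, and put
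\[
N_x:=\{(b,t):(b,t,g_x(b,t))\in O\}.
\]
Then $(O,Y)$ is $(n-1)$-connected, and $H_j(O,Y)\cong\bigoplus_xH_{j-n}(N_x)$.

The homomorphism $u\colon H_n(O,Y)\to\Z^{A_S}$ given by the augmentations $H_0(N_x)\to\Z$ is natural under maps of such data which commute with the $g_x$. This includes enlarging $S$ and shrinking $A$.
\end{lem}

\begin{proof}
A disc of dimension $<n$ can be moved off the graphs by a small change in the last coordinate. This proves the connectivity.

The sets $O$, $Y$ and $N_x$ are open in products with $\Delta^S$. Pushing along a collar shows that their weak homotopy types do not change when we restrict to the interior of $\Delta^S$. There the graphs are disjoint, and excision and the Thom isomorphism give the formula.

The $x$-component of $u$ is evaluation of the pullback of the Thom class of the diagonal of $S^n\times S^n$ along $(b,t,y)\mapsto(y,g_x(b,t))$. This class is defined over the whole closed simplex, which proves naturality.
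\end{proof}

Let $f\colon K\to\R^n$ be a PL embedding. Call the triangulation of $K$ \emph{adapted} to $f$ if $f$ identifies $K$ with a full subcomplex of a triangulation $T$ of $S^n$. Any two PL embeddings have a common adapted triangulation. Let $N(\sigma)$ be the open star of $\sigma$ in $T$, with $N(\emptyset):=S^n$. Define
\begin{align*}
C_f(\sigma)&:=N(\sigma)\setminus K,\\
Y_f(\sigma,S,A)&:=\{(t,y)\in\Delta^S\times N(\sigma):y\ne x(t)\text{ for all }x\in A_S\}.
\end{align*}

\begin{lem}\label{actual}
$Y_f$ is a sampled realization over $\cA$, and $C_f$ is the realization which Proposition~\ref{tot} assigns to it.
\end{lem}

\begin{proof}
Apply Lemma~\ref{thom} to $O=\Delta^S\times N(\sigma)$. The set $N_x$ is contractible if $\sigma\subseteq\im x$, and is empty otherwise. If $\sigma\ne\emptyset$, then $O$ is contractible. If $\sigma=\emptyset$, then $u$ sends the fundamental class of $S^n$ to the constant function $1$. The exact sequence of $(O,Y_f)$ gives the first assertion.

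The spaces $C_f(\sigma)$ are simply connected by general position. The inclusions $\Delta^S\times C_f(\sigma)\subseteq Y_f(\sigma,S,K)$ give a map $C_f\to\holim_\cP Y_f(-,S,K)$. We must show that the resulting map $\widetilde C_*(C_f)\to D$ is an equivalence.

For every subcomplex $A$, possibly empty, the same inclusions and Lemma~\ref{thom} give a natural map
\begin{equation}\label{alex}
C_*(S^n,S^n\setminus A)\longrightarrow\holim_\cP\Z^{A_S}[n]\simeq C^{n-*}(A),
\end{equation}
which sends the fundamental class to $1$. It is thus an equivalence when $A$ is a simplex or is empty. Both sides satisfy Mayer--Vietoris, so it is an equivalence for all $A$. Dividing by the fundamental class gives the claim for $\sigma=\emptyset$. For $\sigma\ne\emptyset$, take the fibre of the restriction from $A=K$ to $A=K\setminus U_\sigma$, and use excision.
\end{proof}

\section{Complements of formal embeddings}\label{s:formal}

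This section proves the following result, which is the only place where formal embeddings are used.

\begin{prop}\label{windows}
Let $K$ have $e$ components, and let $k=e\cdot k(m,n)$.
\begin{enumerate}
\item[(i)] If $K$ has a formal embedding of order $k$ in $\R^n$, then there is a sampled realization over $\cF$.
\item[(ii)] Suppose the triangulation is adapted to $f_0$ and $f_1$, and that $f_0^k$ and $f_1^k$ are homotopic through formal embeddings. Then $Y_{f_0}$ and $Y_{f_1}$ are equivalent over $\cF$.
\end{enumerate}
\end{prop}

To apply $F$ to a sample, we have to place the sample among the $k$ coordinates. The next lemma shows that the space of ways of doing so is highly connected. It is a variant of the connectivity of deleted products of a simplex \cite{BSS}.

\begin{lem}\label{slots}
Let $\Lambda$ be a compact contractible polyhedron, and let $Q_1,\dots,Q_r$ be pairwise disjoint nonempty finite subsets of $\Lambda$. The space of $\lambda\in\Lambda^k$ having a coordinate in each $Q_i$ is $(k-r-1)$-connected.
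\end{lem}

\begin{proof}
Call this space $\Pi$. It is contractible if $r=0$, and there is nothing to prove if $k<r$. Otherwise, let $\Pi'$ be the analogous subspace of $\Lambda^{k-1}$. Let $\Pi'_i\supseteq\Pi'$ be the space obtained by dropping the condition on $Q_i$. Then
\[
\Pi=(\Pi'\times\Lambda)\cup\bigcup_i(\Pi'_i\times Q_i).
\]
Contracting $\Lambda$, we see that $\Pi$ is equivalent to a union of mapping cylinders of the inclusions $\Pi'\to\Pi'_i$, glued along $\Pi'$. By induction on $k$, the space $\Pi'$ is $(k-r-2)$-connected and each $\Pi'_i$ is $(k-r-1)$-connected. So the inclusions are $(k-r-1)$-connected. Up to homotopy, $\Pi$ is therefore obtained from one $\Pi'_i$ by attaching cells of dimension $\ge k-r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{windows}]
Assume first that $K$ is connected, and let $F$ be a formal embedding. Put $c:=\nu+\ell+n+3$.

\emph{Step 1: parameters.} Take the disjoint union of the finite set $K_{[p]}$ and of all closed simplices of $K$. Join each component to a new point by an arc. The result is a compact contractible polyhedron $\Lambda$. There is a continuous map $\varphi\colon\Lambda\times\Delta^p\to K$ with
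\[
\varphi(x,t)=x(t)\ \text{ for }x\in K_{[p]},\qquad\varphi(z,t)=z\ \text{ for }z\text{ in a simplex}.
\]
It extends over the arcs because $K$ is connected and $\Delta^p$ is contractible. For $w\in K$, let $\Lambda_w$ be the finite set of copies of $w$ in the simplices.

For $A\in\cF$, let $\Pi_A\subseteq\Lambda^k$ consist of those $\lambda$ among whose coordinates every element of $A_{[p]}$ occurs. Let $\Pi_{A,w}\subseteq\Pi_A$ consist of those which also have a coordinate in $\Lambda_w$. Since $|A_{[p]}|\le\nu p^m$, all these spaces are $c$-connected by Lemma~\ref{slots}. Put
\[
B(\emptyset,A):=\Pi_A,\qquad B(\sigma,A):=\{(w,\lambda):w\in U_\sigma,\ \lambda\in\Pi_{A,w}\}\quad(\sigma\ne\emptyset).
\]
We use the following case of Smale's theorem \cite{Sm}: a proper PL map with $c$-connected fibres and contractible target has $c$-connected source. Applied to $B(\sigma,A)\to U_\sigma$, it shows that $B(\sigma,A)$ is $c$-connected.

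For $x\in A_S$, define $g_x\colon B(\sigma,A)\times\Delta^S\to\R^n$ by
\[
g_x:=F_a\bigl(\varphi(\lambda_1,t),\dots,\varphi(\lambda_k,t)\bigr),
\]
where $a$ is any index such that $\lambda_a\in A_{[p]}$ restricts to $x$. For $\sigma\ne\emptyset$, define $g$ by the same formula, with $\lambda_a\in\Lambda_w$. By Definition~\ref{formal}, the choice of $a$ does not matter. The maps are therefore continuous, by gluing over finitely many closed sets. Moreover
\begin{equation}\label{coincide}
g_x=g_{x'}\iff x(t)=x'(t),\qquad g_x=g\iff x(t)=w .
\end{equation}

\emph{Step 2: neighbourhoods.} Let $\varepsilon=(\varepsilon_\sigma)_{\sigma\ne\emptyset}$ be a family of positive continuous functions on the sets $U_\sigma$, with $\varepsilon_\tau\le\varepsilon_\sigma$ on $U_\tau$ for $\sigma\subseteq\tau$. Put
\begin{align*}
O_\varepsilon(\emptyset,S,A)&:=B(\emptyset,A)\times\Delta^S\times S^n,\\
O_\varepsilon(\sigma,S,A)&:=\{(w,\lambda,t,y)\in B(\sigma,A)\times\Delta^S\times\R^n:|y-g|<\varepsilon_\sigma(w)\}.
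\end{align*}
Let $Y_\varepsilon\subseteq O_\varepsilon$ be the complement of the graphs of the $g_x$, $x\in A_S$. Both are diagrams on $K_+^{\rm op}\times\cP\times\cF^{\rm op}$. The structure maps are inclusions, except that the maps to $\sigma=\emptyset$ forget $w$. Lemma~\ref{thom} applies by \eqref{coincide}. In particular $Y_\varepsilon$ is $(n-2)$-connected.

For $\sigma=\emptyset$, each $N_x$ is $B(\emptyset,A)\times\Delta^S$. Hence $u$ gives $H_{n-1}Y_\varepsilon\cong H(\emptyset,S,A)$, and there is no other reduced homology in degrees $\le c$.

For $\sigma\ne\emptyset$, the space $O_\varepsilon$ is $c$-connected. The set
\[
N_x(\varepsilon)=\{|g_x-g|<\varepsilon_\sigma(w)\}\subseteq B(\sigma,A)\times\Delta^S
\]
is an open neighbourhood of the closed subpolyhedron $\Gamma_x:=\{w=x(t)\}$. If $\sigma\not\subseteq\im x$, then $\Gamma_x$ is empty. Otherwise $\Gamma_x$ maps properly onto the convex set $\{t:x(t)\in U_\sigma\}$, with fibres $\Pi_{A,x(t)}$, so it is $c$-connected.

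Any open neighbourhood of $\Gamma_x$ contains $N_x(\varepsilon)$ for a suitable $\varepsilon$. Indeed, $|g_x-g|$ is positive outside the neighbourhood by \eqref{coincide}, and the projection to $U_\sigma$ is proper. So the minimum of $|g_x-g|$ over the part of each fibre outside the neighbourhood is a positive lower semicontinuous function of $w$. We take a positive continuous function below it.

There are finitely many $(\sigma,S,A,x)$. We can thus choose $\varepsilon^1\ge\varepsilon^2\ge\cdots$ such that
\begin{itemize}
\item $N_x(\varepsilon^1)$ is empty whenever $\Gamma_x$ is empty;
\item $N_x(\varepsilon^{i+1})$ lies in a regular neighbourhood of $\Gamma_x$ contained in $N_x(\varepsilon^i)$.
\end{itemize}
Then $N_x(\varepsilon^{i+1})\to N_x(\varepsilon^i)$ is zero on reduced homology in degrees $\le c$. Write $Y^i:=Y_{\varepsilon^i}$. By Lemma~\ref{thom}, for every $\sigma$, the map $u$ is a pro-isomorphism $\{H_{n-1}Y^i\}\to H$. The other towers $\{\widetilde H_jY^i\}$, $j\le c$, are pro-zero.

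\emph{Step 3: the limit.} Let $Y':=\holim_iY^i$, and fix $(\sigma,S,A)$. By the Milnor sequence, $\pi_{n-1}Y'$ maps onto $\lim_i\pi_{n-1}Y^i=H(\sigma,S,A)$. Lifting a basis gives a map $W\to Y'$ from a wedge of $(n-1)$-spheres. The towers $\{H_j(Y^i,W)\}$ are pro-zero for $j\le c$.

We use the relative Hurewicz theorem for towers \cite[Chapter II, \S4]{MS}: if a tower of pairs of simply connected spaces has pro-zero relative homology in degrees $\le c$, then it has pro-zero relative homotopy in degrees $\le c$. By the Milnor sequence again, $W\to Y'$ is $(c-1)$-connected.

So $Y'$ is simply connected, $u$ gives a natural isomorphism $H_{n-1}Y'\cong H$, and $Y'$ has no other reduced homology in degrees $\le n+\ell+\nu$. The indexing poset has dimension $\le\ell+\nu$. By Lemma~\ref{trunc}, $Y'$ has a truncation. This proves (i).

\emph{Step 4: homotopies.} For (ii), carry out the same construction with $B(\sigma,A)\times[0,1]$ in place of $B(\sigma,A)$, using the given homotopy. Choose the $\varepsilon^i$ to work for the homotopy and for both of its ends. We obtain diagrams $Y'$, $Y'_0$, $Y'_1$ as in Step 3, and maps $Y'_j\to Y'$.

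At the end $j$ we have $g=f_j(w)$ and $g_x=f_j(x(t))$. Choose $\varepsilon^1_\sigma(w)$ smaller than the distance from $f_j(w)$ to the complement of the open star $N(\sigma)$ for $f_j$. Then forgetting $w$ and $\lambda$ gives maps $Y'_j\to Y_{f_j}$. All these maps commute with $u$. Hence a truncation of $Y'_j$ is equivalent to $Y_{f_j}$ over $\cF$, and it is also a truncation of $Y'$. Uniqueness in Lemma~\ref{trunc} proves (ii).

If $K$ has $e$ components, form one polyhedron $\Lambda$ for each of them, and give each $k(m,n)$ of the coordinates. The spaces $\Pi_A$ and $\Pi_{A,w}$ become products of $c$-connected spaces. Nothing else changes.
\end{proof}

\section{From realizations to embeddings}\label{s:surgery}

We now prove the geometric half of the main results.

\begin{thm}\label{surgery}
\begin{enumerate}
\item[(i)] If $D$ has a realization, then $K$ has a PL embedding in $\R^n$.
\item[(ii)] Let $n\ge5$, and let the triangulation of $K$ be adapted to $f_0$ and $f_1$. If the realizations $C_{f_0}$ and $C_{f_1}$ are equivalent, then $f_0$ and $f_1$ are PL ambient isotopic in $S^n$.
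\end{enumerate}
\end{thm}

We work with topological manifolds, and use the following results.
\begin{enumerate}
\item[(S1)] Simply connected surgery relative to the boundary works in dimensions $\ge4$, and the $\pi$-$\pi$ theorem holds in dimensions $\ge6$. Normal maps are classified up to normal bordism by maps to the simply connected space $G/\mathrm{Top}$. Homotopy spheres of dimension $\ge4$ are spheres. See \cite{Wa,KS,FQ}.
\item[(S2)] A topological embedding of a polyhedron in a PL manifold, in codimension $\ge3$, can be approximated by PL embeddings. This can be done relative to a subpolyhedron on which it is already PL \cite{Br}.
\item[(S3)] PL concordant embeddings of a compact polyhedron in $S^n$, in codimension $\ge3$, are PL ambient isotopic \cite{Li,Hu}.
\end{enumerate}

\subsection{The dissected complex}

Let $C$ be a realization, and let $L$ be the cone on $K$ with apex $v$. The simplices of $L$ are the $\sigma\in K$ and the joins $\sigma v$, $\sigma\in K_+$. Consider the diagram on $L^{\rm op}$ whose value at $\sigma$ is a point and whose value at $\sigma v$ is $C(\sigma)$. Its values have the homotopy types of finite complexes. Replace it by an equivalent cofibrant diagram $X[-]$ of finite complexes, with colimit $X$. Put
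\[
\partial X[\rho]:=\bigcup_{\rho'\supsetneq\rho}X[\rho'],\qquad
P(\sigma):=\bigcup_{\sigma\subsetneq\tau\in K}X[\tau],\qquad
\Sigma(\sigma):=P(\sigma)\cup X[\sigma v].
\]
Then $P(\sigma)\cap X[\sigma v]=\partial X[\sigma v]$. Also $\Sigma(\sigma)=\partial X[\sigma]$ for $\sigma\ne\emptyset$, and $\Sigma(\emptyset)=X$.

\begin{lem}\label{spheres}
$\Sigma(\sigma)$ is a homotopy sphere of dimension $n-|\sigma|$. If $\tau\supset\sigma$ has exactly one more vertex, then the natural map
\[
H_{n-|\sigma|}\Sigma(\sigma)\longrightarrow H_{n-|\sigma|}(X[\tau],\partial X[\tau])\cong H_{n-|\tau|}\Sigma(\tau)
\]
is an isomorphism.
\end{lem}

\begin{proof}
The inclusion $\partial X[\sigma v]\to P(\sigma)$ is the homotopy colimit of the maps $C(\tau)\to\mathrm{pt}$, $\tau\supsetneq\sigma$. So it is $2$-connected, or both spaces are empty. Since $X[\sigma v]$ is simply connected, so is $\Sigma(\sigma)$.

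The same description gives
\[
\widetilde C_*\Sigma(\sigma)\simeq\operatorname{cofibre}\Bigl(\hocolim_{\tau\supsetneq\sigma}D(\tau)\to D(\sigma)\Bigr).
\]
The diagram $D$ is freely generated by one element at each simplex. So this homotopy colimit is the span of the generators $\tau\supsetneq\sigma$, and the cofibre is $\Z[n-|\sigma|]$, generated by $\sigma$. Up to sign, the map in the statement is the coefficient of $\tau$ in the coboundary of $\sigma$.
\end{proof}

The proof also identifies $H_n(X,X[v])$ with $H^0(K)$. We orient $X$ by the class that maps to $1$.

A \emph{dissected normal map} is a map $h\colon M\to X$ from a closed stably framed $n$-manifold, with a decomposition into compact manifolds $M[\rho]$, $\rho\in L$, such that
\begin{itemize}
\item $h(M[\rho])\subseteq X[\rho]$;
\item $\dim M[\rho]=n-\dim\rho$ and $\partial M[\rho]=\bigcup_{\rho'\supsetneq\rho}M[\rho']$;
\item the interior of $M[\rho]$ has a product neighbourhood with fibre the simplex $\rho$, in which the pieces indexed by the faces of $\rho$ correspond to the dual cells of that simplex.
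\end{itemize}
The model is given by the preimages of the dual cones under a simplicial map $M\to L$ \cite{Co}. These are manifold ads in the sense of \cite{Wa}. By transversality, every map from a stably framed manifold to $X$ is homotopic to a dissected one. This also holds relative to a boundary that is already dissected. All pieces inherit stable framings, so each $M[\rho]\to X[\rho]$ is a normal map.

We will repeatedly use the following replacement. Let $V$ be a normal bordism, relative to the boundary, from $M[\rho]\to X[\rho]$ to $M'\to X[\rho]$. Replace $M[\rho]\times\rho$ by
\[
(V\times\partial\rho)\cup(M'\times\rho).
\]
The result is a dissected normal map, normally bordant to $h$, with piece $M'$ at $\rho$. Only the pieces indexed by faces of $\rho$ have changed.

\subsection{Proof of the main result of the section}

\begin{proof}[Proof of Theorem~\ref{surgery}]
(i) Start with a dissected homotopy equivalence $M=S^n\to X$ of degree one. We treat the simplices $\sigma\in K$ in order of decreasing dimension. For each we arrange that $M[\sigma]$ is a disc, and that $M[\sigma v]\to X[\sigma v]$ is a homotopy equivalence.

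Put $b:=n-\dim\sigma\ge3$, $N:=M[\sigma v]$, and $P_M:=\bigcup_{\sigma\subsetneq\tau\in K}M[\tau]$. Consider the normal map of triads
\begin{equation}\label{triad}
(M[\sigma];N,P_M)\longrightarrow(X[\sigma];X[\sigma v],P(\sigma)).
\end{equation}
By induction and gluing, it is a homotopy equivalence on the pair $(P_M,\partial P_M)$. By Lemma~\ref{spheres} and induction on $|\sigma|$, the map $\partial M[\sigma]\to\Sigma(\sigma)$ has degree $\pm1$.

The target of \eqref{triad} is a Poincar\'e triad. Indeed, $X[\sigma]$ is contractible and its boundary is a homotopy sphere. Duality holds for this sphere and for $P(\sigma)$. So it holds for the simply connected complementary piece $X[\sigma v]$, by the five lemma.

We claim that \eqref{triad} is normally bordant, relative to $P_M$, to a homotopy equivalence from a disc.

\emph{Case $b\ge6$.} The spaces $X[\sigma v]$ and $X[\sigma]$ are simply connected, so the $\pi$-$\pi$ theorem gives a homotopy equivalence. Its source is contractible, with boundary a homotopy sphere. Hence it is a disc.

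\emph{Case $b=5$.} The surgery obstruction of $N\to X[\sigma v]$ relative to the boundary equals that of $\partial M[\sigma]\to\Sigma(\sigma)$. It vanishes, because the latter map bounds. Do surgery on $N$, and then on the interior of $M[\sigma]$, where the obstruction group $L_5(\Z)$ is zero. The result is again a disc.

\emph{Case $b\le4$.} Here the link of $\sigma$ consists of $r\ge0$ points, and $r=0$ if $b=3$. If $r=0$, then $X[\sigma v]\simeq S^{b-1}$, so the target is equivalent to $(D^b,S^{b-1})$.

If $r>0$, then $b=4$ and $P_M$ is a union of $r$ three-dimensional discs. The reduced homology of $X[\sigma v]$ is $\pi_2=H_2=\Z^r/\Z$. It is generated by the boundary spheres of the discs, suitably oriented, with the single relation that their sum is zero. Embed the discs in $S^3$ accordingly. The map on their boundaries then extends over their complement, and any extension is a homology isomorphism. This gives a homotopy equivalence of triads from $D^4$ which extends the given map on $P_M$.

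In either situation, normal maps relative to $P_M$ are classified by pointed maps from $X[\sigma]/P(\sigma)$ to $G/\mathrm{Top}$. The former space is equivalent to $S^0$ or to a wedge of circles. So all such normal maps are bordant, and the claim is proved.

The bordism in the claim is carried out in $M$ by two replacements, first at $\sigma v$ and then at $\sigma$. Neither changes a piece that was treated earlier. This completes the induction.

Finally, $M[v]\to X[v]$ is a degree one normal map to a simply connected Poincar\'e pair, and it is an equivalence on the boundary. Its surgery obstruction is that of $M\to X$, which is normally bordant to a homotopy equivalence. After surgery on $M[v]$, the manifold $M$ is therefore a homotopy sphere. So $M\cong S^n$.

Let $\sigma^*$ be the dual cone of $\sigma$ in $K$. It is the cone on $\partial\sigma^*=\bigcup_{\tau\supsetneq\sigma}\tau^*$. In order of decreasing dimension of $\sigma$, embed $\sigma^*$ in the disc $M[\sigma]$ by coning the embedding $\partial\sigma^*\to\partial M[\sigma]$ already constructed. The interiors of the $M[\sigma]$ are disjoint. So we obtain a topological embedding of $K=\bigcup\sigma^*$ in $S^n$. By (S2) there is a PL embedding, and it misses a point.

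(ii) Let $T_j$ be the triangulation of $S^n$ that goes with $f_j$. Map $T_j$ simplicially to $L$ by sending all vertices outside $K$ to $v$. This dissects $S^n$. The piece $M_j[\sigma]$ is the dual cell of $\sigma$ in $T_j$. It is a disc, and it meets $K$ in $\sigma^*$. The piece $M_j[\sigma v]$ is the order complex of the poset of simplices of $T_j$ which contain $\sigma$ and do not lie in $K$. So it is a deformation retract of $C_{f_j}(\sigma)$.

Build $X$ from the common realization. We obtain dissected maps $h_j\colon S^n\to X$ which are homotopy equivalences on all pieces. Both have degree one, because \eqref{alex} sends the fundamental class to $1$. So they extend to a homotopy equivalence
\[
V=S^n\times[0,1]\longrightarrow X\times[0,1].
\]
Dissect it relative to the ends.

Repeat the induction of (i), keeping the ends fixed. The piece $V[\sigma]$ has dimension $b+1$. If $b+1\ge5$, the first two cases above apply as they stand.

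If $b=3$, then $\sigma$ is maximal. Choose a homeomorphism $M_0[\sigma]\cong M_1[\sigma]$ whose restriction to the boundary $2$-sphere is homotopic to $h_1^{-1}h_0$. It yields a homotopy equivalence from $(D^3,S^2)\times[0,1]$ with the given ends. Normal maps relative to the ends are classified by $\pi_1(G/\mathrm{Top})=0$, so we may use this one.

After the last surgery, every $V[\sigma]$ is a disc, and $V$ is an $h$-cobordism between two copies of $S^n$. Hence $V\cong S^n\times[0,1]$. We may take this homeomorphism to be the identity on both ends, since an orientation-preserving homeomorphism of $S^n$ is isotopic to the identity \cite{KS}.

The product $\sigma^*\times[0,1]$ is the cone on
\[
(\partial\sigma^*\times[0,1])\cup(\sigma^*\times\{0,1\}).
\]
Coning inside the discs $V[\sigma]$ therefore gives a topological concordance from $f_0$ to $f_1$. Add product collars at both ends. Then (S2) gives a PL concordance, and (S3) gives an ambient isotopy.
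\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
An embedding $f$ gives the formal embedding $f^k$. For the converse, we may assume $n\le2m$, by general position. Then $k(m,n)\le k(m)$. We may also assume that $K$ is connected: a formal embedding restricts to each component, and the components can be embedded in disjoint balls.

Proposition~\ref{windows}(i) gives a sampled realization over $\cF$. It extends over $\cA$ by Proposition~\ref{helly}, and yields a realization of $D$ by Proposition~\ref{tot}. Theorem~\ref{surgery}(i) gives the embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{isotopy}]
By general position we may assume $n\le2m+1$. Then $m\geq2$, $n\ge5$, and $k(m,n)\le k(m)$. Choose a triangulation adapted to both embeddings. By Propositions~\ref{windows}(ii) and~\ref{helly}, the sampled realizations $Y_{f_0}$ and $Y_{f_1}$ are equivalent. By Lemma~\ref{actual} and the uniqueness in Proposition~\ref{tot}, so are the realizations $C_{f_0}$ and $C_{f_1}$. Apply Theorem~\ref{surgery}(ii).
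\end{proof}

\begin{proof}[Proof of Theorem~\ref{moore}]
One direction is Theorem~\ref{surgery}(i). Conversely, an embedding gives formal embeddings of all orders. Propositions~\ref{windows}(i), \ref{helly} and~\ref{tot} then give a realization for any triangulation of $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tower}]
Let $Z$ be the realization of the semi-simplicial space whose $r$-simplices are the chains $V_0\subsetneq\dots\subsetneq V_r$ in $\cB_k(K)$, together with a point of $V_0^k$. Each $V_0^k$ is open in $K^k$, so the projection $Z\to K^k$ is a Serre microfibration \cite[Proposition 2.8]{GRW}.

The fibre over $x$ is the nerve of the poset of those $V$ which contain all the $x_a$. This poset is nonempty and downward directed, so its nerve is contractible. A Serre microfibration with weakly contractible fibres is a Serre fibration \cite[Lemma 2.2]{We05}. Hence $Z\to K^k$ has a section. Fix one.

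A point of $T_k\Emb(K,\R^n)$ assigns to each chain a map $\Delta^r\to\Emb(V_0,\R^n)$, compatibly with faces. Evaluating these embeddings on the $k$ coordinates gives a map $Z\to(\R^n)^k$. Its composite with the section is a formal embedding of order $k$.

This construction sends paths to homotopies through formal embeddings. It sends the point defined by an embedding $f$ to $f^k$. The corollary now follows from Theorems~\ref{main} and~\ref{isotopy}.
\end{proof}

\end{document}
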